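\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{rmq}{\medskip\noindent\textbf{Remark.}}{\medskip}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\pr}{pr}
\newcommand*{\C}{\mathbb C}
\newcommand*{\E}{\mathbb E}
\newcommand*{\N}{\mathbb N}
\renewcommand*{\P}{\mathbb P}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\R}{\mathbb R}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\cF}{\mathcal F}
\newcommand*{\cG}{\mathcal G}
\newcommand*{\cL}{\mathcal L}
\newcommand*{\cN}{\mathcal N}
\newcommand*{\cP}{\mathcal P}
\newcommand*{\cQ}{\mathcal Q}
\newcommand*{\cR}{\mathcal R}
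\newcommand*{\cS}{\mathcal S}

\begin{document}

\title{\textbf{An effective Kronecker theorem and large values of the Weyl remainder of Euclidean balls}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a quantitative linear independence theorem for the lengths of the periodic billiard orbits of the disk, in which the number of digits of precision grows polynomially with the number of orbits. As an application, we show that the remainder in the two-term Weyl law of the disk is not $O(\lambda^{1/2})$. More precisely, for the unit ball of $\R^n$, $n\geq 2$, with Dirichlet or Neumann boundary condition, the remainder is $\Omega_\pm\left(\lambda^{n-3/2}(\log\lambda)^{1/5-\varepsilon}\right)$, and such values of both signs occur in every interval $[X,2X]$ with $X$ large. The best previous bound was $\Omega(\lambda^{n-3/2})$.
\end{abstract}

\section{Introduction}

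\subsection{Context}

Many error terms in number theory and spectral geometry behave, after normalization, like trigonometric series $\sum_j A_j\sin(\lambda\ell_j+\gamma_j)$. There are two classical ways of showing that such a series takes large values. Dirichlet's approximation theorem is effective and needs no information on the frequencies $\ell_j$, but it is only useful when the phases $\gamma_j$ are suitably aligned. Kronecker's theorem allows arbitrary phases, but it requires linear independence, and making it effective requires lower bounds for linear forms in the $\ell_j$.

The Gauss circle problem shows how far apart the two methods are. Let $P(\lambda)$ be the number of points of $\Z^2$ of norm at most $\lambda$, minus $\pi\lambda^2$. With the first method, Hardy \cite{Har} proved that
$$P(\lambda)=\Omega_-\left(\lambda^{1/2}(\log\lambda)^{1/4}\right).$$
Hafner \cite{Haf}, Soundararajan \cite{Sou} and recently Lamzouri \cite{Lam} gained powers of $\log\log\lambda$, still relying on the fact that all the phases are equal. The second method is the one used for the opposite sign, where Corr\'adi and K\'atai \cite{CK} gained a factor which is smaller than every power of $\log\lambda$. The loss comes from bounding a linear form in algebraic numbers by means of its norm, in a field of very large degree (see \cite{AFIT} for recent bounds of this kind).

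\medskip

Up to scaling, $P$ is the remainder in Weyl's law for a square flat torus. In this paper we study the same question for the unit ball of $\R^n$, $n\geq2$. Let $\cN(\lambda)$ be the number of eigenvalues of the Laplacian which are at most $\lambda^2$, counted with multiplicity. We set $\beta=1/4$ for the Dirichlet condition and $\beta=3/4$ for the Neumann condition. The two-term Weyl law reads
\begin{equation}\label{Weyl}
\cN(\lambda)=\frac{\lambda^n}{2^n\,\Gamma(n/2+1)^2}+\frac{2\beta-1}{(n-1)!}\,\lambda^{n-1}+\cR(\lambda),
\end{equation}
with $\cR(\lambda)=o(\lambda^{n-1})$. For the disk, the main terms are $\lambda^2/4\mp\lambda/2$.

Upper bounds for $\cR$ have followed those for $P$. For the disk, Kuznetsov and Fedosov \cite{KF} and Colin de Verdi\`ere \cite{CdV} obtained $O(\lambda^{2/3})$, and Guo, M\"uller, Wang and Wang \cite{GMWW} and Huxley \cite{Hux} obtained $O(\lambda^{131/208+\varepsilon})$. Bounds of the same strength, in every dimension and for both boundary conditions, are due to Guo, Jiang, Wang and Yang \cite{GJWY}. In the other direction, Eswarathasan, Polterovich and Toth \cite{EPT} proved that $|\cR(\lambda)|\gg\lambda^{n-3/2}$ on average. To our knowledge this is the best known lower bound, and it was not known whether $\cR(\lambda)/\lambda^{n-3/2}$ is bounded, even for the disk.

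Hardy's argument does not carry over. The frequencies are now the lengths
$$\ell_{p,q}:=2q\sin\frac{\pi p}{q}\qquad(1\leq p<q/2)$$
of the billiard orbits which close up after $q$ reflections and $p$ turns. Each reflection shifts the phase by $\pm\pi/2$, so the four classes of $q$ modulo $4$ cancel one another at the points given by Dirichlet's theorem. On the other hand, the $\ell_{p,q}$ satisfy many linear relations, and those with $q\leq Q$ generate a field of degree exponential in $Q$. For a non-zero linear form in these lengths, the norm gives a bound which is doubly exponentially small in $Q$.

We will not bound every linear form. Instead we show that there cannot be many independent small ones, which is enough to extract a large family with the following property.

\begin{defi}
Let $\delta>0$. A finite family $(\ell_j)_{j\in J}$ of real numbers is $\delta$-dissociated if $\left|\sum_{j\in J}c_j\ell_j\right|\geq\delta$ for every non-zero $c\in\{0,\pm1,\pm2\}^J$.
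\end{defi}

\subsection{Organization of the paper and statements of results}

Section \ref{Kro} is arithmetical. Its main result is the following.

\begin{thm}\label{Diss}
Let $Q$ be large enough, and let $\cP$ be the set of pairs $(p,q)$ with $q$ prime, $Q/2<q\leq Q$ and $1\leq p<q/2$. There is a subset $J\subset\cP$ with $\#J\geq Q^2/(\log Q)^3$ such that $(\ell_j)_{j\in J}$ is $\delta$-dissociated, where
\begin{equation}\label{delta}
\delta:=\exp\left(-Q^{5/2}(\log Q)^3\right).
\end{equation}
\end{thm}

If the statement failed, the lengths would satisfy many approximate linear relations. From those we build a non-zero determinant whose Galois conjugates are small \emph{on average}, so that the degree of the field disappears when we take the norm. This is an interpolation determinant in the sense of Laurent \cite{Lau}. Its non-vanishing comes from a zero estimate proved in Section \ref{Zero}. The determinant is constructed and estimated in Sections \ref{Gal} and \ref{Det}. In Section \ref{Large} we deduce a substitute for Kronecker's theorem (Proposition \ref{Riesz}).

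\medskip

In Section \ref{App} we express a local average of $\cR$ as a sum over periodic orbits (Proposition \ref{Trace}), and we obtain our main theorem.

\begin{thm}\label{Main}
Let $n\geq2$, and consider either boundary condition. For every large enough $X$, there exist $\lambda_+,\lambda_-\in[X,2X]$ such that
$$\pm\cR(\lambda_\pm)\geq\lambda_\pm^{\,n-3/2}\,\frac{(\log\lambda_\pm)^{1/5}}{(\log\log\lambda_\pm)^{6n}}.$$
In particular, $\cR(\lambda)/\lambda^{n-3/2}$ is bounded neither from above nor from below.
\end{thm}

\begin{cor}\label{Eig}
Write the $k$-th Dirichlet (resp.\ Neumann) eigenvalue of the unit disk as $4k+4\sqrt k+r_k$ (resp.\ $4k-4\sqrt k+r_k$). Then
$$r_k=\Omega_\pm\left(k^{1/4}(\log k)^{1/5}(\log\log k)^{-12}\right).$$
\end{cor}

\begin{rmq}
\begin{itemize}
\item[i)] The analogy with the circle problem suggests that the true exponent of $\log\lambda$ is $1/4$. We do not reach it. Our exponent $1/5$ comes from the exponent $5/2$ in (\ref{delta}). The value $1/4$ corresponds to the exponent $2$, below which Theorem \ref{Diss} is false by the pigeonhole principle.
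\item[ii)] All the constants in this paper are effectively computable.
\end{itemize}
\end{rmq}

We need a classical estimate for the number of zeros of Bessel functions, uniformly in the order. A proof is included in an appendix.

\medskip

\textbf{Notations.} Throughout, $Q$ is a large real number, $L:=\log Q$, $\cQ$ is the set of primes in $(Q/2,Q]$, and $\delta$ is given by (\ref{delta}). The letter $p$ denotes an integer, not necessarily prime nor coprime to $q$. We write $\N=\{0,1,\dots\}$ and $\zeta_q=e^{2\pi i/q}$. Euler's function is $\varphi$ and the divisor function is $\tau$. On $\C^m$, $|\cdot|$ is the Euclidean norm and $\langle y,z\rangle=\sum y_jz_j$. Implied constants are absolute in Section \ref{Kro}, and may depend on $n$ afterwards.

\section{An effective Kronecker theorem}\label{Kro}

\subsection{A zero estimate on small boxes}\label{Zero}

We first show that a box with very short sides, in a subgroup of $\C^r$ of large rank, does not lie on a hypersurface of small degree. As in the zero estimates of Masser \cite{Mas} and Masser and W\"ustholz \cite{MW}, we intersect translates of the hypersurface. The point here is that the side of the box is only logarithmic in $r$.

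\begin{prop}\label{ZE}
Let $r,d\geq1$ be integers, $\mu\geq4\log(4d)$ and $v_1,\dots,v_K\in\C^r$. Assume that for every linear subspace $W\subsetneq\C^r$, the images of the $v_j$ in $\C^r/W$ span a $\Q$-vector space of dimension at least $\mu\codim W$. Let $R$ be an integer with $2^R>Kr\log(4d)$. Then no non-zero polynomial of degree at most $d$ vanishes on
$$\Big\{\sum_{j=1}^Kx_jv_j \;\Big|\; x\in\{0,\dots,R\}^K\Big\}.$$
\end{prop}

We use two standard lemmas: a form of B\'ezout's inequality, and an edge-isoperimetric inequality. Say that $Z\subset\C^r$ is a \emph{$d$-set} if it is the common zero set of a family of polynomials of degree at most $d$. Components are irreducible components.

\begin{lem}\label{Bez}
Let $V\subset\C^r$ be an irreducible variety and $Z$ a $d$-set. Then $\sum_Y d^{\dim Y}\deg Y\leq d^{\dim V}\deg V$, where $Y$ runs over the components of $V\cap Z$.
\end{lem}

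\begin{proof}
This is clear if $V\subset Z$. Otherwise, some equation of $Z$ does not vanish on $V$. It cuts $V$ in components $V_i$ of dimension $\dim V-1$, with $\sum\deg V_i\leq d\deg V$. Each $Y$ is a component of some $V_i\cap Z$, and we conclude by induction on $\dim V$.
\end{proof}

\begin{lem}\label{Iso}
Let $A$ be a non-empty finite subset of an abelian group, and let $v_1,\dots,v_s$ be $\Z$-linearly independent elements of that group. There are at most $\frac12\#A\log_2\#A$ pairs $(a,j)$ such that $a\in A$ and $a+v_j\in A$, where $\log_2$ is the logarithm in base $2$.
\end{lem}

\begin{proof}
Splitting $A$ into cosets, we may assume that the group is $\Z^s$ with its standard basis. If $\#A\geq2$, some hyperplane $\{x_j=c+1/2\}$, $c\in\Z$, cuts $A$ into parts of sizes $1\leq a_1\leq a_2$. At most $a_1$ pairs cross this hyperplane. The result follows by induction, since $a_1\log_2a_1+a_2\log_2a_2+2a_1\leq(a_1+a_2)\log_2(a_1+a_2)$.
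\end{proof}

\begin{proof}[Proof of Proposition \ref{ZE}]
Give an irreducible variety $V$ the weight $(4d)^{-\codim V}\deg V$. For a non-empty $d$-set $Z\neq\C^r$, let $w(Z)$ be the total weight of its components, and define $u(Z)$ by $w(Z)=(4d)^{-u(Z)}$. Every component of $Z$ has codimension at least $u(Z)$, so $u(Z)\leq r$. By Lemma \ref{Bez}, if $V\not\subset Z$, the total weight of the components of $V\cap Z$ is at most a quarter of the weight of $V$. Taking $V=\C^r$, we get $u(Z)\geq1/\log(4d)$. The same lemma shows that $Z$ has at most $d^k$ components of codimension $k$.

Let $\theta_jw(Z)$ be the total weight of the components $V$ of $Z$ such that $V+v_j$ is not a component of $Z$. We claim that, whenever $Z\cap(Z-v_j)$ is non-empty,
\begin{equation}\label{drop}
w(Z\cap(Z-v_j))\leq(1-\theta_j/2)\,w(Z).
\end{equation}
Indeed, the components common to $Z$ and $Z-v_j$ have total weight $(1-\theta_j)w(Z)$, and in each of the two sets the remaining components have total weight $\theta_jw(Z)$. A component $Y$ of the intersection which is not a common component is strictly contained in a component $V$ of one of the two sets. By maximality of $Y$, this $V$ is not contained in the other set, and $Y$ is a component of the intersection of $V$ with it. Such $Y$ therefore have total weight at most $2\cdot\frac14\theta_jw(Z)$, which proves (\ref{drop}).

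Next we claim that
\begin{equation}\label{move}
\sum_{j=1}^K\theta_j\geq\frac{\mu}{2}\,u(Z).
\end{equation}
Group the components of $Z$ into classes under translation by $\sum\Z v_j$. The members of a class have the same weight, the same codimension $k\geq u(Z)$ and the same stabilizer $W\subset\C^r$. This stabilizer is an algebraic subgroup, hence a linear subspace, and $\codim W\geq k\geq1$. The class is thus identified with a subset $A$ of $\C^r/W$ with $\#A\leq d^k$. By hypothesis, at least $\mu k$ of the $v_j$ are $\Z$-linearly independent modulo $W$. By Lemma \ref{Iso}, the number of pairs $(a,j)$ with $a\in A$ and $a+v_j\notin A$ is at least
$$\#A\left(\mu k-\tfrac k2\log_2d\right)\geq\#A\,\frac{\mu}{2}\,u(Z).$$
Multiplying by the weight and summing over the classes gives (\ref{move}).

Now suppose that a non-zero polynomial $F$ of degree at most $d$ vanishes on the box. For $a\in\{0,\dots,R\}^K$, let
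$$Z_a:=\Big\{y\in\C^r \;\Big|\; F\big(y+\textstyle\sum x_jv_j\big)=0\text{ for all integers }0\leq x_j\leq a_j\Big\},\qquad S_a:=\sum_{j=1}^K2^{a_j}.$$
Each $Z_a$ is a $d$-set which contains $0$ and differs from $\C^r$. Assume that all the $a_j$ are less than $R$. By (\ref{move}) applied to $Z_a$, there is an index $j$ with $\theta_j\geq2\log(4d)\,u(Z_a)\,2^{a_j}/S_a$. Let $a'$ be obtained by adding $1$ to $a_j$. Then $Z_{a'}=Z_a\cap(Z_a-v_j)$, and (\ref{drop}) gives
$$u(Z_{a'})\geq u(Z_a)+\frac{\theta_j}{2\log(4d)}\geq u(Z_a)\Big(1+\frac{2^{a_j}}{S_a}\Big)=u(Z_a)\,\frac{S_{a'}}{S_a}.$$
Start from $a=0$ and repeat this step until some coordinate reaches $R$. The ratio $u(Z_a)/S_a$ never decreases, so at the end $2^R\leq S_a\leq K\,u(Z_a)/u(Z_0)\leq Kr\log(4d)$. This is a contradiction.
\end{proof}

\subsection{Approximate relations and Galois conjugation}\label{Gal}

We begin the proof of Theorem \ref{Diss}. Let $J\subset\cP$ be maximal such that $z:=(\ell_j)_{j\in J}$ is $\delta$-dissociated, and let $m:=\#J$. We have $m\geq1$, since $\ell_{p,q}\geq4p\geq4$. In this section and the next, we assume for a contradiction that
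\begin{equation}\label{hyp}
m<Q^2/L^3.
\end{equation}

If $j\in\cP\setminus J$, maximality gives a linear form of absolute value less than $\delta$ in which $\ell_j$ has coefficient $\pm1$ or $\pm2$. Hence, for every $j\in\cP$, the number $2\ell_j$ is within $2\delta$ of $\langle b,z\rangle$ for some $b\in\{-4,\dots,4\}^m$. For $q\in\cQ$ and $a\in(\Z/q\Z)^\times$, we have $2q\sin(2\pi a/q)=\pm\ell_{p,q}$ for some $(p,q)\in\cP$. We may therefore fix vectors $b_{q,a}\in\{-4,\dots,4\}^m$ with
\begin{equation}\label{rel}
\left|\langle b_{q,a},z\rangle-4q\sin(2\pi a/q)\right|\leq2\delta.
\end{equation}
We shall take Fourier transforms of these relations, against the following functions.

\begin{lem}\label{Mod}
For each odd prime $q$, there is a space $\cF_q$ of odd functions $(\Z/q\Z)^\times\to\Q$ which is an irreducible $\Q$-representation of $(\Z/q\Z)^\times$ for the action $(s\cdot f)(x)=f(s^{-1}x)$, and has dimension $\varphi(q-1)$. It has a basis of integer-valued functions $f_{q,j}$ such that $\sum_j|f_{q,j}(x)|\leq\tau(q-1)$ for every $x$.
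\end{lem}

\begin{proof}
A primitive root identifies the space of all functions with $\Q[T]/(T^{q-1}-1)$. Let $\cF_q$ be the ideal generated by $h=\prod_l\big(1-T^{(q-1)/l}\big)$, where $l$ runs over the prime divisors of $q-1$. The $(q-1)$-th roots of unity at which $h$ does not vanish are exactly the primitive ones. Hence $\cF_q\simeq\Q(\zeta_{q-1})$ is irreducible, with basis $T^jh$, $0\leq j<\varphi(q-1)$. The factor $l=2$ makes its elements odd. Finally, the absolute values of the coefficients of $h$ add up to at most $\prod_l2\leq\tau(q-1)$.
\end{proof}

Let $\cG:=\prod_{q\in\cQ}(\Z/q\Z)^\times$. It is the Galois group of the field $E$ generated by the $\zeta_q$, $q\in\cQ$, where $s=(s_q)$ acts by $\sigma_s(\zeta_q)=\zeta_q^{s_q}$. Let $\cF:=\bigoplus_{q\in\cQ}\cF_q$. The summands are irreducible and pairwise non-isomorphic representations of $\cG$, so every subrepresentation of $\cF$ is a sum of some of them. Since $\varphi(k)\gg k/\log\log k$, we have $\dim\cF\gg Q^2/(L\log L)$. Setting $\mu:=20L$, we deduce from (\ref{hyp}) that
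\begin{equation}\label{dim}
\dim\cF>\mu m.
\end{equation}

For $f=(f_q)\in\cF$ and $s\in\cG$, write $f(s):=\sum_qf_q(s_q)$ and $\|f\|:=\sum_q\max|f_q|$. Define a $\Q$-linear map $P:\cF\to E^m\subset\C^m$ and a linear form $\cL$ on $\C^m$ by
\begin{equation}\label{defP}
P(f):=\sum_{q\in\cQ}\frac1{q^2}\sum_{a,x\in(\Z/q\Z)^\times}f_q(x)\,\zeta_q^{ax}\,b_{q,a},\qquad\cL(y):=\frac{\langle y,z\rangle}{4i}.
\end{equation}

\begin{lem}\label{Val}
For $f\in\cF$ and $s\in\cG$, we have
$$\sigma_sP(f)=P(s\cdot f),\qquad|\sigma_sP(f)|\leq4Q\|f\|,\qquad\left|\cL(\sigma_sP(f))-f(s^{-1})\right|\leq\delta\|f\|.$$
Moreover, $P$ is injective.
\end{lem}

\begin{proof}
The first formula is a change of variable in $x$, and it reduces the other two to the case $s=1$. The second one holds because $|b_{q,a}|\leq4\sqrt m\leq4Q$. For the third one, note that $\sum_a\zeta_q^{ax}\sin(2\pi a/q)=\frac q{2i}(\mathbf 1_{x=-1}-\mathbf 1_{x=1})$. As $f_q$ is odd, this gives
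$$\frac1{q^2}\sum_{a,x}f_q(x)\,\zeta_q^{ax}\cdot4q\sin(2\pi a/q)=4if_q(1),$$
and we apply (\ref{rel}). In particular, for each basis function $f_{q,j}$ there is an $s$ with
\begin{equation}\label{half}
|\cL(\sigma_sP(f_{q,j}))|\geq1/2.
\end{equation}
Thus the subrepresentation $\ker P$ contains no $\cF_q$, and it is zero.
\end{proof}

So if $f$ is integer-valued, \emph{every} conjugate of $P(f)$ lies close to a hyperplane on which $\cL$ is an integer. To apply Proposition \ref{ZE}, we pass to a subspace in which $P(\cF)$ is well distributed. We choose it canonically, so that it is stable under $\cG$. This is the usual Harder--Narasimhan argument, used in Diophantine approximation by Faltings and W\"ustholz \cite{FW}.

\begin{lem}\label{HN}
There is a non-empty subset $\cQ'\subset\cQ$ with the following property. Let $\cF':=\bigoplus_{q\in\cQ'}\cF_q$, and let $U$ be the $\C$-span of $P(\cF')$. For every subspace $W\subsetneq U$, the image of $P(\cF')$ in $U/W$ has dimension at least $\mu\dim_\C(U/W)$ over $\Q$.
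\end{lem}

\begin{proof}
For a subspace $W\subset\C^m$, set $\Psi(W):=\dim_\Q P^{-1}(W)-\mu\dim_\C W$. We have $\Psi(W\cap W')+\Psi(W+W')\geq\Psi(W)+\Psi(W')$. Hence the subspaces at which $\Psi$ is maximal are stable under intersection, and there is a smallest one, which we call $U$. Let $\cF':=P^{-1}(U)$. By maximality, $P(\cF')$ spans $U$. By (\ref{dim}), $\Psi(U)\geq\Psi(\C^m)>0$, so $\cF'\neq0$.

For $s\in\cG$, let $U_s$ be the span of $P(s\cdot\cF')=\sigma_sP(\cF')$. Conjugation preserves the rank of a matrix over $E$, so $\dim U_s=\dim U$, and hence $\Psi(U_s)\geq\Psi(U)$. Therefore $U\subset U_s$, so $U_s=U$ and $s\cdot\cF'\subset\cF'$. Thus $\cF'$ is a sum of some of the $\cF_q$. Finally, $\Psi(W)\leq\Psi(U)$ is the required inequality.
\end{proof}

\subsection{The determinant}\label{Det}

\begin{proof}[Proof of Theorem \ref{Diss}]
We keep the assumption (\ref{hyp}). Let $r:=\dim U$, so that $1\leq r\leq m$. Choose $r$ coordinates such that the corresponding projection $\pr:\C^m\to\C^r$ is bijective on $U$. Let $\cL'$ be the linear form on $\C^r$ such that $\cL=\cL'\circ\pr$ on $U$.

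\medskip\noindent\textit{Construction.} Let $R:=\lceil10L\rceil$, and let $\mathcal B\subset\cF'$ be the set of combinations of the $f_{q,j}$, $q\in\cQ'$, with coefficients in $\{0,\dots,R\}$. If $f\in\mathcal B$, then $\max|f_q|\leq R\tau(q-1)$, and in particular $\|f\|\leq Q^2$. Now take $s$ uniformly at random in $\cG$. The random variables $f_q(s_q^{-1})$ are independent, and they are centered since $f_q$ is odd. Hence
$$\E\left(f(s^{-1})^2\right)\leq V:=R^2\sum_{k\leq Q}\tau(k)^2\ll QL^5.$$
With $t:=\lceil2\sqrt V\rceil\ll Q^{1/2}L^{5/2}$, Chebyshev's inequality gives
\begin{equation}\label{Cheb}
\P\left(|f(s^{-1})|>t\right)\leq1/4\qquad\text{for every }f\in\mathcal B.
\end{equation}

Set $d:=4(2t+1)r$ and $N:=\binom{d+r}r$. We have $d\leq Q^3$, so $\mu\geq4\log(4d)$. There are $K\leq Q^2$ vectors $\pr P(f_{q,j})$ with $q\in\cQ'$, and $2^R\geq Q^6>Kr\log(4d)$. By Lemma \ref{HN}, Proposition \ref{ZE} applies to these vectors. So there are $f^{(1)},\dots,f^{(N)}\in\mathcal B$ such that, with $y_k:=\pr P(f^{(k)})$,
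$$\Delta:=\det\left(y_k^\alpha\right)_{k,\alpha}\neq0.$$
Here $1\leq k\leq N$, and $y^\alpha$ runs over the $N$ monomials of degree at most $d$ in $r$ variables.

\medskip\noindent\textit{Lower bound.} Let $\Gamma\subset\Q^r$ be the lattice generated by $\Z^r$ and the vectors $q^{-2}\pr(b_{q,a})$. Its index $I:=[\Gamma:\Z^r]$ is at most $\prod_{q\in\cQ}q^{2(q-1)}$, so $\log I\ll Q^2$. Let $g$ be a matrix whose columns form a basis of $\Gamma$, so that $\det g=\pm1/I$. By (\ref{defP}), the coordinates of $g^{-1}y_k$ are algebraic integers. The substitution $y\mapsto gy$ acts on polynomials of degree at most $d$ with determinant $(\det g)^{Nd/(r+1)}$, because $\sum_\alpha\alpha_1=Nd/(r+1)$. Hence $I^{Nd/(r+1)}\Delta$ is a non-zero algebraic integer of $E$. Its norm has absolute value at least $1$, that is
\begin{equation}\label{low}
\frac1N\,\E\left(\log|\sigma_s\Delta|\right)\geq-\frac d{r+1}\log I\geq-O(tQ^2).
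\end{equation}

\medskip\noindent\textit{Upper bound.} Fix $s\in\cG$. By Lemma \ref{Val}, for $f\in\mathcal B$ the vector $\sigma_sP(f)$ belongs to $U$ and has norm at most $4Q^3$. In view of (\ref{half}), the norm of $\cL'$ is at least $1/(8Q^3)$. By Lemma \ref{Val} again, there are points $y_k'\in\C^r$ with
$$\cL'(y_k')=f^{(k)}(s^{-1})\in\Z\qquad\text{and}\qquad|y_k'-\sigma_sy_k|\leq\delta_1:=8Q^5\delta<1.$$
Let $M$ and $M'$ be the matrices $((\sigma_sy_k)^\alpha)$ and $((y_k')^\alpha)$. Call $k$ bad if $|f^{(k)}(s^{-1})|>t$, and let $B(s)$ be the number of bad indices. Every multiple of the polynomial $\prod_{j=-t}^t(\cL'-j)$ vanishes at the $y_k'$ for which $k$ is not bad. The multiples of degree at most $d$ form a space of dimension
$$\binom{d-(2t+1)+r}r=N\prod_{j=1}^r\Big(1-\frac{2t+1}{d+j}\Big)\geq N\Big(1-\frac{(2t+1)r}d\Big)=\frac{3N}4.$$
The kernel of $M'$ therefore has dimension $c(s)\geq3N/4-B(s)$. By (\ref{Cheb}), $\E(c(s))\geq N/2$.

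Let $H:=Nd(5Q^3)^d$. Bounding the entries, we see that the operator norms of $M$ and $M-M'$ are at most $H$ and $H\delta_1$ respectively. So all the singular values of $M$ are at most $H$, and $c(s)$ of them are at most $H\delta_1$. Thus $|\sigma_s\Delta|\leq H^N\delta_1^{c(s)}$. As $N\leq(d+1)^r$, we have $\log H\ll dL\ll tQ^2$ by (\ref{hyp}). Averaging over $s$, we get
\begin{equation}\label{up}
\frac1N\,\E\left(\log|\sigma_s\Delta|\right)\leq\frac12\log\delta_1+O(tQ^2).
\end{equation}

Together, (\ref{low}) and (\ref{up}) give $\log(1/\delta)\ll tQ^2\ll Q^{5/2}L^{5/2}$. For large $Q$ this contradicts (\ref{delta}), so (\ref{hyp}) is false.
\end{proof}

\subsection{Large values of sums over periodic orbits}\label{Large}

The sums we need also involve lengths with composite $q$, and these may depend linearly on the others. Let $\cS$ be the set of all pairs $(p,q)$ with $1\leq p<q/2$ and $q\leq Q^{5/4}$. We only require the following information.

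\begin{lem}\label{Sep}
For large $Q$, if $(p,q)\in\cP$ and $(p',q')\in\cS$ are distinct, then $|\ell_{p,q}-\ell_{p',q'}|\geq\delta$.
\end{lem}

\begin{proof}
Suppose first that $\ell_{p,q}=\ell_{p',q'}$. Let $v$ be a valuation of $\overline\Q$ with $v(q)=1$, and let $\zeta=e^{2\pi ip'/q'}$. Up to a root of unity, $2\sin(\pi p'/q')$ equals $1-\zeta$. Its valuation is $1/\varphi(q^j)$ if $\zeta$ has order $q^j$, and it is $0$ if the order of $\zeta$ is not a power of $q$. Since $v(\ell_{p,q})\equiv1/(q-1)$ mod $\Z$, the order of $\zeta$ is $q$. Then $q/q'=\sin(\pi p'/q')/\sin(\pi p/q)$ is a cyclotomic unit, so $q=q'$, and hence $p=p'$.

The difference is therefore a non-zero algebraic integer of $\Q(\zeta_{4qq'})$. This field has degree at most $4Q^{9/4}$, and the conjugates of the difference have modulus at most $4Q^{5/4}$. Taking the norm gives the lower bound $\exp(-O(Q^{9/4}L))\geq\delta$.
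\end{proof}

\begin{prop}\label{Riesz}
Let $Q$ be large, let $J$ be as in Theorem \ref{Diss}, and let $X\geq\delta^{-2}$. Let
$$T(\lambda)=\sum_{j\in\cS}A_j\sin(\lambda\ell_j+\gamma_j)$$
with real $A_j$ and $\gamma_j$. Set $A:=\sum_{j\in\cS}|A_j|$ and $A':=\sum_{j\in J}|A_j|$, and assume that $A>0$. Then, for each choice of sign,
$$\max_{X+1\leq\lambda\leq2X-1}\pm T(\lambda)\geq\frac{A'^2}{4A}-O\big(Ae^{-Q^2}\big).$$
\end{prop}

\begin{proof}
Changing the $\gamma_j$, we may assume that the sign is $+$ and that $A_j\geq0$. Let $\varepsilon:=A'/A\in[0,1]$. As in the theory of Sidon sets (see \cite[Section 5.7]{Rud}), we use the non-negative Riesz product
$$\Pi(\lambda):=\prod_{j\in J}\big(1+\varepsilon\sin(\lambda\ell_j+\gamma_j)\big)=\sum_{c\in\{0,\pm1\}^J}r_c\,e^{i\lambda\langle c,z\rangle},\qquad z=(\ell_j)_{j\in J}.$$
If $c$ has $k$ non-zero coordinates, then $|r_c|=(\varepsilon/2)^k$. In particular $\sum|r_c|\leq2^{Q^2}$.

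Take $\lambda$ uniformly at random in $[X+1,2X-1]$, and let $\xi\in\R$. Since $z$ is $\delta$-dissociated, at most one $c$ satisfies $|\langle c,z\rangle+\xi|<\delta/2$. All the others together contribute $O(2^{Q^2}/(X\delta))=O(e^{-Q^2})$ to $\E(\Pi(\lambda)e^{i\lambda\xi})$. Up to errors of this size, we obtain the following.
\begin{itemize}
\item For $\xi=0$, the exceptional $c$ is $0$, and $\E(\Pi(\lambda))=1$.
\item For $\xi=\ell_j$ with $j\in J$, it is minus the $j$-th basis vector, for which $r_c=i\varepsilon e^{-i\gamma_j}/2$. So $\E(\Pi(\lambda)\sin(\lambda\ell_j+\gamma_j))=\varepsilon/2$.
\item For $\xi=\ell_j$ with $j\notin J$, an exceptional $c$ has at least two non-zero coordinates, by Lemma \ref{Sep} and because all lengths are at least $4$. So $|\E(\Pi(\lambda)\sin(\lambda\ell_j+\gamma_j))|\leq\varepsilon^2/4$.
\end{itemize}
Therefore
$$\E(\Pi)\max T\geq\E(\Pi T)\geq\frac\varepsilon2A'-\frac{\varepsilon^2}4A-O\big(Ae^{-Q^2}\big)=\frac{A'^2}{4A}-O\big(Ae^{-Q^2}\big),$$
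and the result follows since $|T|\leq A$.
\end{proof}

\section{Applications}\label{App}

\subsection{Separation of variables}

Let $\nu_0:=n/2-1$. For $\nu=\nu_0+k$ with $k\in\N$, let $\kappa(\nu)$ be the dimension of the space of spherical harmonics of degree $k$. Let $\cN_\nu(x)$ be the number of eigenvalues at most $x^2$ of the corresponding radial problem, so that $\cN(x)=\sum_\nu\kappa(\nu)\cN_\nu(x)$. All sums over $\nu$ run over $\nu_0+\N$.

Set $c_n:=2/(n-2)!$. If $n=2$, then $\kappa(0)=1$ and $\kappa(\nu)=2$ for $\nu\geq1$. If $n=3$, then $\kappa(\nu)=2\nu$. If $n\geq4$, then
$$\kappa(\nu)=c_n\,\nu\prod_{j=1}^{n-3}(\nu-\nu_0+j)=c_n\nu^{n-2}+O(\nu^{n-4}).$$
In all cases $\kappa$ is non-decreasing. For $0\leq\nu\leq x$, let
$$G(x,\nu):=\frac1\pi\Big(\sqrt{x^2-\nu^2}-\nu\arccos\frac\nu x\Big).$$
Then $G$ and $\partial_\nu G$ vanish at $\nu=x$, and
\begin{equation}\label{der}
\partial_xG=\frac{\sqrt{x^2-\nu^2}}{\pi x},\qquad\partial_\nu^2G=\frac1{\pi\sqrt{x^2-\nu^2}}.
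\end{equation}
Estimates of the following kind underlie the reduction to a lattice point problem in \cite{KF} and \cite{CdV}. The proof is in the appendix.

\begin{lem}\label{Rad}
There is a constant $C=C(n)\geq1$ such that the following hold for large $x$.
\begin{itemize}
\item[i)] If $\nu\leq x-Cx^{1/3}$ and $\eta\geq Cx^{1/2}(x-\nu)^{-3/2}$, then
$$\lfloor G(x,\nu)+\beta-\eta\rfloor\leq\cN_\nu(x)\leq\lfloor G(x,\nu)+\beta+\eta\rfloor.$$
\item[ii)] If $\nu>x-Cx^{1/3}$, then $\cN_\nu(x)=O(1)$. If $\nu>x+\nu_0$, then $\cN_\nu(x)=0$.
\end{itemize}
\end{lem}

By the trapezoidal rule, followed by two integrations by parts,
$$\sum_{\nu\leq x}\kappa(\nu)G(x,\nu)=c_n\int_0^xy^{n-2}G(x,y)\,\mathrm dy+O(x^{n-2})=\frac{2x^n}{\pi\,n!}\int_0^1\frac{u^n\,\mathrm du}{\sqrt{1-u^2}}+O(x^{n-2}).$$
The main term is the first term of (\ref{Weyl}). Also $\sum_{\nu\leq x}\kappa(\nu)=2x^{n-1}/(n-1)!+O(x^{n-2})$. With Lemma \ref{Rad} ii), we deduce that
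\begin{equation}\label{RE}
\cR(x)=\sum_{\nu\leq x}\kappa(\nu)D_\nu(x)+O(x^{n-2}),\qquad D_\nu(x):=\cN_\nu(x)-G(x,\nu)-\beta+\frac12.
\end{equation}

\subsection{A smoothed trace formula}

Fix an even smooth function $\rho\geq0$, supported in $[-1/2,1/2]$ and of integral $1$. Let $\hat\rho(\xi):=\int\rho(t)e^{i\xi t}\,\mathrm dt$. This function is real and rapidly decreasing, as is its derivative, and $\hat\rho(\xi)\geq\cos1$ for $|\xi|\leq2$. Let $\chi$ be a smooth function with values in $[0,1]$, supported in $[1/Q,1-1/Q]$, equal to $1$ on $[2/Q,1-2/Q]$, and such that $\chi^{(j)}\ll_jQ^j$.

The formula below is a version of the periodic orbit expansion of Balian and Bloch \cite{BB} and Berry and Tabor \cite{BT}. We need its error term to be uniform in $Q$.

\begin{prop}\label{Trace}
Let $Q$ be large and $Q\leq\log\lambda$. Then
$$\int\rho(t)\,\cR\Big(\lambda+\frac tQ\Big)\,\mathrm dt=\lambda^{n-3/2}\bigg(\sum_{q\leq Q^2}\ \sum_{1\leq p<q/2}A_{p,q}\sin(\lambda\ell_{p,q}+\gamma_{p,q})+O(1)\bigg),$$
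where $\gamma_{p,q}:=2\pi(q\beta-p\nu_0)+\pi/4$ and, with $\vartheta=\pi p/q$,
$$A_{p,q}:=\frac{c_n}{\sqrt\pi}\,q^{-3/2}(\cos\vartheta)^{n-2}(\sin\vartheta)^{1/2}\,\chi(\cos\vartheta)\,\hat\rho(\ell_{p,q}/Q).$$
\end{prop}

Let $\psi(y):=y-\lfloor y\rfloor-1/2$. We use two estimates of van der Corput (see \cite[Theorem 2.2]{GK} and \cite[Chapter 2]{Kra}). If $f$ is real and $C^2$ on an interval of length at most $H$, where $H\geq1$, and if $f''$ is monotonic with $f''\asymp\Lambda>0$, then the sums over the integers of this interval satisfy
\begin{equation}\label{vdC}
\sum_ke^{2\pi if(k)}\ll H\Lambda^{1/2}+\Lambda^{-1/2},\qquad\sum_k\psi(f(k))\ll H\Lambda^{1/3}+\Lambda^{-1/2}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{Trace}]
We average (\ref{RE}) over $x=\lambda+t/Q$. A term is called negligible if it is $O(\lambda^{n-3/2})$.

\medskip\noindent\textit{Step 1: the range $\nu>\lambda-\lambda^{4/5}$ is negligible for each $x$.} By Lemma \ref{Rad} we always have $D_\nu(x)=O(1)$, so the range $x-\nu\leq\lambda^{1/2}$ is negligible. Split the rest into intervals on which $x-\nu\asymp H$, with $H$ dyadic and $\lambda^{1/2}\ll H\ll\lambda^{4/5}$. On such an interval we may use a single $\eta\asymp\lambda^{1/2}H^{-3/2}$, and then
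$$-\eta-\psi(G(x,\nu)+\beta-\eta)\leq D_\nu(x)\leq\eta-\psi(G(x,\nu)+\beta+\eta).$$
By (\ref{der}), $\partial_\nu^2G\asymp(\lambda H)^{-1/2}$. By (\ref{vdC}) and partial summation, the interval contributes
$$\ll\lambda^{n-2}\left(\lambda^{1/2}H^{-1/2}+H^{5/6}\lambda^{-1/6}+(\lambda H)^{1/4}\right),$$
and the sum over $H$ is negligible.

\medskip\noindent\textit{Step 2: Fourier expansion.} Let $\nu\leq\lambda-\lambda^{4/5}$, and set $s_\nu:=(1-\nu^2/\lambda^2)^{1/2}\geq\lambda^{-1/10}$. We may take $\eta\ll\lambda^{-7/10}$ in Lemma \ref{Rad}, and (\ref{der}) gives
$$G(\lambda+t/Q,\nu)=G(\lambda,\nu)+\frac{ts_\nu}{\pi Q}+O(\lambda^{-9/10}).$$
The function
$$y\mapsto\int\rho(t)\Big\lfloor y+\frac{ts_\nu}{\pi Q}\Big\rfloor\,\mathrm dt=y-\frac12+\sum_{q\geq1}\hat\rho\Big(\frac{2qs_\nu}Q\Big)\frac{\sin(2\pi qy)}{\pi q}$$
has derivative $O(Q/s_\nu)$. So $\int\rho(t)D_\nu(\lambda+t/Q)\,\mathrm dt$ equals the last series at $y=G(\lambda,\nu)+\beta$, up to $O(Q\lambda^{-3/5})$. These errors add up to a negligible term. We are left with
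\begin{equation}\label{Four}
\operatorname{Im}\sum_{q\geq1}\frac{e^{2\pi iq\beta}}{\pi q}\sum_{\nu\leq\lambda-\lambda^{4/5}}\kappa(\nu)\,\hat\rho\Big(\frac{2qs_\nu}Q\Big)e^{2\pi iqG(\lambda,\nu)}.
\end{equation}

\medskip\noindent\textit{Step 3: truncation.} Split the inner sum of (\ref{Four}) using the weights $\chi(\nu/\lambda)$ and $1-\chi(\nu/\lambda)$, which have total variation $O(1)$. Consider an interval of length at most $H$, $H\geq1$, on which $s_\nu\asymp\Phi$. There $q\,\partial_\nu^2G\asymp q/(\lambda\Phi)$. By (\ref{vdC}) and partial summation, with either weight, this interval contributes
\begin{equation}\label{piece}
\ll\frac{\lambda^{n-2}}q\Big(1+\frac{q\Phi}Q\Big)^{-2}\bigg(H\Big(\frac q{\lambda\Phi}\Big)^{1/2}+\Big(\frac{\lambda\Phi}q\Big)^{1/2}\bigg)
\end{equation}
to the $q$-th term. The sum of (\ref{piece}) over all $q$ is
$$\ll\lambda^{n-3/2}\Big(\frac{HQ^{1/2}}{\lambda\Phi}+\Phi^{1/2}\Big).$$
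The support of $1-\chi(\nu/\lambda)$ is covered by one interval with $H=2\lambda/Q$ and $\Phi=1$, and by intervals with dyadic $\Phi\ll Q^{-1/2}$ and $H\asymp\lambda\Phi^2$. Its total contribution is therefore negligible. The support of $\chi(\nu/\lambda)$ is covered by intervals with dyadic $Q^{-1/2}\ll\Phi\leq1$ and $H\asymp\lambda\Phi^2$. For those, the sum of (\ref{piece}) over $q>Q^2$ is $\ll\lambda^{n-3/2}Q^{-1}\Phi^{-1/2}$, and the total is again negligible.

We may thus insert $\chi(\nu/\lambda)$ in (\ref{Four}) and restrict to $q\leq Q^2$. The condition $\nu\leq\lambda-\lambda^{4/5}$ is then redundant. Replacing $\kappa(\nu)$ by $c_n\nu^{n-2}$ costs $O(\lambda^{n-3}L)$.

\medskip\noindent\textit{Step 4: stationary phase.} By the Poisson summation formula, the inner sum is now
$$c_n\lambda^{n-1}\sum_{p\in\Z}e^{-2\pi ip\nu_0}\int_0^1a(u)e^{i\lambda h(u)}\,\mathrm du,$$
where
$$a(u)=u^{n-2}\chi(u)\,\hat\rho\Big(\frac{2q\sqrt{1-u^2}}Q\Big),\qquad h(u)=2q\big(\sqrt{1-u^2}-u\arccos u\big)+2\pi pu.$$
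We have $h'(u)=2(\pi p-q\arccos u)$ and $h''(u)=2q/\sqrt{1-u^2}\geq2$. If $p\leq0$ or $p\geq q/2$, then $|h'|\geq(1+|p|)Q^{-O(1)}$ on the support of $\chi$. Integrating by parts twice, we see that these integrals add up to $O(Q^{O(1)}\lambda^{-2})$.

If $1\leq p<q/2$, then $h$ has a single critical point $u_0=\cos\vartheta$, with $h(u_0)=\ell_{p,q}$ and $h''(u_0)=2q/\sin\vartheta$. As $1-u_0\gg Q^{-4}$, the derivatives of $a$ and $h$ of any fixed order are $O(Q^{O(1)})$ on an interval containing $u_0$ and the support of $\chi$. Since $h''\geq2$, the same holds for the increasing change of variable defined by $h(u)-h(u_0)=w^2$, and for its inverse. For smooth compactly supported $b$, we have
$$\int b(w)e^{i\lambda w^2}\,\mathrm dw=e^{i\pi/4}\sqrt{\pi/\lambda}\;b(0)+O\big(\lambda^{-1}\|b''\|_{L^1}\big).$$
Hence
$$\int_0^1a(u)e^{i\lambda h(u)}\,\mathrm du=a(u_0)\Big(\frac{\pi\sin\vartheta}{\lambda q}\Big)^{1/2}e^{i(\lambda\ell_{p,q}+\pi/4)}+O\big(Q^{O(1)}\lambda^{-1}\big).$$
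Because $Q\leq\log\lambda$, the error terms have a negligible sum, and the main terms give the stated formula.
\end{proof}

\subsection{Large values of the remainder}

\begin{proof}[Proof of Theorem \ref{Main}]
Take $Q:=(\log X)^{2/5}(\log\log X)^{-2}$. For large $X$ we have $X\geq\delta^{-2}$, and Proposition \ref{Trace} applies to every $\lambda\in[X,2X]$. Since $\ell_{p,q}\geq4p$, we have
$$|A_{p,q}|\ll p^{1/2}q^{-2}(1+p/Q)^{-2}.$$
Summing first over $q>Q^{5/4}$ and then over $p$, we see that the pairs outside $\cS$ contribute $O(Q^{1/4})$. With $T(\lambda):=\sum_{j\in\cS}A_j\sin(\lambda\ell_j+\gamma_j)$, this gives
\begin{equation}\label{fin}
\int\rho(t)\,\cR(\lambda+t/Q)\,\mathrm dt=\lambda^{n-3/2}\left(T(\lambda)+O(Q^{1/4})\right).
\end{equation}
Summing instead over $q>2p$, we get, with the notations of Proposition \ref{Riesz},
$$A\ll\sum_{p\geq1}p^{-1/2}(1+p/Q)^{-2}\ll Q^{1/2}.$$

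Let $J$ be given by Theorem \ref{Diss}. As $\#\cQ\ll Q/L$, only $O(Q^2L^{-4})$ pairs of $\cP$ fail to satisfy $L^{-3}\leq p/q\leq1/2-L^{-3}$. So at least $\frac12Q^2L^{-3}$ pairs of $J$ satisfy these inequalities. For them $\chi(\cos\vartheta)=1$ and $\ell_{p,q}\leq2Q$, so $A_{p,q}\gg Q^{-3/2}L^{-3(n-3/2)}$. Therefore $A'\gg Q^{1/2}L^{3/2-3n}$.

By Proposition \ref{Riesz}, for each sign there is $\lambda\in[X+1,2X-1]$ with
$$\pm T(\lambda)\gg Q^{1/2}L^{3-6n}\gg(\log X)^{1/5}(\log\log X)^{2-6n}.$$
This dominates the error term in (\ref{fin}). Since $\rho$ is a probability density, some point $\lambda_\pm=\lambda+t/Q$ of $[X,2X]$ satisfies
$$\pm\cR(\lambda_\pm)\gg X^{n-3/2}(\log X)^{1/5}(\log\log X)^{2-6n}.$$
For large $X$, the factor $(\log\log X)^2$ absorbs the implied constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Eig}]
Let $\lambda_k^2$ be the $k$-th eigenvalue, and let $W(\lambda):=\lambda^2/4+(2\beta-1)\lambda$, which is increasing for $\lambda\geq1$. Weyl's law gives $\lambda_k=2\sqrt k+O(1)$, so $r_k=4(W(\lambda_k)-k)+O(1)$. For $k=\cN(\lambda_+)$ we have $\lambda_k\leq\lambda_+$, and hence $W(\lambda_k)-k\leq-\cR(\lambda_+)$. For $k=\cN(\lambda_-)+1$ we have $\lambda_k>\lambda_-$, and hence $W(\lambda_k)-k\geq-\cR(\lambda_-)-1$. In both cases $k\asymp X^2$, and we apply Theorem \ref{Main} with $n=2$.
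\end{proof}

\section*{Appendix: counting radial eigenvalues}

We use the Liouville--Green approximation in the following form \cite[Chapter 6, Theorem 2.2]{Olv}. Let $f>0$ be smooth on a half-line $(y_0,+\infty)$, let $\xi'=f^{1/2}$, and assume that $\mathcal V(y):=\int_y^{+\infty}|f^{-1/4}(f^{-1/4})''|$ is finite. Then $w''+fw=0$ has solutions $f^{-1/4}e^{\pm i\xi}(1+\varepsilon_\pm)$, where $|\varepsilon_\pm|$ and $f^{-1/2}|\varepsilon_\pm'|$ are at most $e^{\mathcal V}-1$. The facts about Bessel functions of fixed order which we use can be found in \cite[Chapters VII and XV]{Wat}.

\begin{proof}[Proof of Lemma \ref{Rad}]
The radial eigenfunctions with eigenvalue $x^2>0$ are $r\mapsto r^{-\nu_0}J_\nu(xr)$. The Dirichlet condition is $J_\nu(x)=0$, and the Neumann condition is $xJ_\nu'(x)=\nu_0J_\nu(x)$.

\medskip

i) Fix $\nu$ and let $\eta_0(x):=x^{1/2}(x-\nu)^{-3/2}$, which is decreasing for $x>\nu$. We work on the half-line where $\eta_0\leq C^{-3/2}$, that is $\nu\leq x-Cx^{1/3}$, with $C$ large. In the variable $y=\log x$, the function $J_\nu$ satisfies $w''+fw=0$ with $f=x^2-\nu^2$, and we may take $\xi=\pi G(x,\nu)$. We have
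$$\mathcal V\ll\int_x^{+\infty}\frac{t^3\,\mathrm dt}{(t^2-\nu^2)^{5/2}}\leq x^2f^{-3/2}\leq\eta_0,$$
and $f^{-3/2}\,\mathrm df/\mathrm dy\leq2\eta_0$. As $x\to+\infty$, we have $\xi=x-\pi\nu/2+o(1)$. Comparing with the asymptotic behaviour of $J_\nu$ at infinity, we get, uniformly in $\nu$,
$$xJ_\nu'(x)+i\sqrt f\,J_\nu(x)=\sqrt{2/\pi}\;f^{1/4}e^{i(\xi+\pi/4)}\left(1+O(\eta_0)\right).$$
The left-hand side therefore has a continuous argument $\theta=\xi+\pi/4+O(\eta_0)$. The zeros of $J_\nu$ are the points where $\theta\in\pi\Z$, and at those points $\mathrm d\theta/\mathrm dy=\sqrt f>0$. By McMahon's formula, the $l$-th positive zero of $J_\nu$ is $j_{\nu,l}=(l+\nu/2-1/4)\pi+o(1)$, so $\theta(j_{\nu,l})=l\pi$ for large $l$. Hence, on the whole half-line, $J_\nu$ has exactly $\lfloor\theta(x)/\pi\rfloor$ zeros in $(0,x]$. This proves the Dirichlet case.

For the Neumann case, we use the expansion
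$$\frac{xJ_\nu'(x)}{J_\nu(x)}=\nu-2\sum_{l\geq1}\frac{x^2}{j_{\nu,l}^2-x^2}.$$
This function decreases from $\nu\geq\nu_0$ to $-\infty$ on $[0,j_{\nu,1})$, and from $+\infty$ to $-\infty$ between consecutive zeros. Each of these intervals thus accounts for exactly one eigenvalue, the first one being $0$ when $\nu=\nu_0$. On our half-line the function equals $\sqrt f\cot\theta$, so
$$\cN_\nu(x)=\Big\lfloor\frac\theta\pi+\frac12+\frac1\pi\arctan\frac{\nu_0}{\sqrt f}\Big\rfloor.$$
Since $f^{-1/2}\leq\eta_0$, the Neumann case follows.

\medskip

ii) The quadratic form of the radial problem is
$$\int_0^1\Big(u'(r)^2+\frac{k(k+n-2)}{r^2}\,u(r)^2\Big)r^{n-1}\,\mathrm dr,\qquad k=\nu-\nu_0.$$
By the min-max principle, $\cN_\nu(x)$ is non-increasing in $\nu$, and it vanishes if $k>x$. It remains to apply i) to the largest $\nu\leq x-Cx^{1/3}$, for which $G(x,\nu)\ll(x-\nu)^{3/2}x^{-1/2}\ll1$.
\end{proof}

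\end{document}
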